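\documentclass{amsart}

\usepackage{amssymb,amsmath}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\newcommand{\C}{{\mathbf{C}}}
\newcommand{\Rat}{{\bf Rat}}
\newcommand{\CPN}[1]{{\bf CP}^{#1}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\Ob}{\operatorname{Ob}}
\newcommand{\rmd}{\operatorname{rem}}
\newcommand{\ev}{\operatorname{ev}}

\title{Spaces of Rational Maps to Hypersurfaces and the Tsen-Lang Bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
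Segal's theorem on spaces of rational maps is proved for maps from $\CPN{m}$
to a very general hypersurface of degree $d$ in $\CPN{n}$, for every $m$ and
every $n\geqslant d^m+m+2$. For $n+1<d^m$ it is false. The proof rests on
generic smoothness, on perverse sheaves and on a truncated simplicial
resolution.
\end{abstract}

\maketitle

\section{Introduction.}

A holomorphic map between compact complex manifolds is a rigid object.
Nevertheless, the holomorphic maps of high degree, taken together, may
reproduce the topology of the space of continuous maps. The problem is to
decide for which sources and targets they do.

Much is known when the source is a curve. Segal \cite{Segal} settled the case
of projective space, and his theorem was carried over to Grassmannians, toric
varieties and other targets with a dense orbit \cite{Kirwan,Guest,BHM}. Cohen,
Jones and Segal \cite{CJS} proposed a general framework. Browning and Sawin
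\cite{BS} studied the cohomology of spaces of rational curves on affine
hypersurfaces in very many variables. Recently Beraldo \cite{Beraldo} proved
that the space of rational curves through a very general point of a rationally
connected variety turns into the double loop space after a suitable sphere is
glued on infinitely many times.

For sources of higher dimension the first theorem is due to Mostovoy
\cite{M1,M2}, who treated maps $\CPN{m}\to\CPN{n}$. It has been extended to
toric targets \cite{MM} and to arbitrary projective sources \cite{Aumonier}.
In these cases the maps are given by polynomials subject to no equations, and
the proofs depend on it. For maps of degree $e$ from $\CPN{m}$ to a
hypersurface of degree $d$ in $\CPN{n}$, with $m>1$, we know of no earlier
theorem of Segal's type. Browning and Yamagishi \cite{BY} and Mishra
\cite{Mishra} have shown that this space is irreducible and of the expected
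dimension if $n+1>2^d(d-1)\binom{de+m-1}{m-1}$, a condition which excludes
large $e$. (Work of Hase-Liu on the same two properties is announced in
\cite{Mishra}.) A count of parameters suggests that the true threshold is
$n+1>d^m$. This is the inequality of the Tsen-Lang theorem, and also the
condition that the $m$th Chern character of the hypersurface be positive;
compare \cite{dJS}. We shall prove that this is the threshold for Segal's
theorem, up to an additive constant.

\medskip

Let $Y\subset\CPN{n}$ be a smooth hypersurface of degree $d\geqslant 2$. A
holomorphic map $F:\CPN{m}\to Y$ will be called {\em free} if
\[H^1(\CPN{m},F^*T_Y(-1))=0.\]
For $m=1$ this is the usual notion, and for $m=0$ it is no condition. The
degree of a map is the degree of the polynomials defining it.

Fix a hyperplane $H\subset\CPN{m}$ and a map $f:H\to Y$ of degree
$e\geqslant 1$. Write $\Rat_f$ for the space of holomorphic maps
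$\CPN{m}\to Y$ of degree $e$ which extend $f$, and $\Omega^{2m}Y$ for the
space of continuous such maps. The latter, if non-empty, has the homotopy type
of the $2m$-fold loop space of $Y$ (of one component, when $m=1$).

\begin{thm}\label{main}
Let $m\geqslant 1$ and $n\geqslant d^m+m+2$, and let $Y\subset\CPN{n}$ be a
very general hypersurface of degree $d$. For every $k$ there exists $e_0$ such
that, for all $e\geqslant e_0$ and for a general free map $f:H\to Y$ of degree
$e$, the inclusion
\[\Rat_f\to\Omega^{2m}Y\]
induces isomorphisms of integral homology groups and of homotopy groups in all
dimensions smaller than $k$.
\end{thm}

As usual, ``general'' means outside a proper closed subvariety, and ``very
general'' means outside countably many. The next result shows that the maps $f$
exist and that the bound on $n$ cannot be lowered by more than $m+3$.

\begin{thm}\label{sharp}
{\rm (a)} Under the hypotheses of Theorem~\ref{main}, for all $e\geqslant 1$
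and $0\leqslant m'\leqslant m$ the free maps $\CPN{m'}\to Y$ of degree $e$ form
a non-empty smooth irreducible variety.

{\rm (b)} If $Y$ is any smooth hypersurface with $n+1<d^m$ and $e$ is large,
then $\Rat_f$ is empty for a general free map $f:H\to Y$ of degree $e$.
\end{thm}

As in \cite{M1}, we view $\Rat_f$ as the complement of a discriminant in a
contractible space and resolve the discriminant by Vassiliev's method
\cite{V}. The contractible space is now a singular cone $Z$ rather than a
vector space, and two things which are immediate in the linear case require
proof. The first is that tuples of polynomials with many common zeros have high
codimension in $Z$. The second is that the values of an element of $Z$ at
several points are homologically independent. To obtain this independence we
embed $Z$ in a larger cone, where the equation of $Y$ is imposed only to a
finite order at the chosen points. The larger cone has the same vertex, so the
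two can be compared by local arguments.

Section~\ref{free} introduces $Z$, and section~\ref{dim} estimates the
dimensions of its strata. In section~\ref{res} Theorem~\ref{main} is reduced to
the statement about values, and in section~\ref{relax} this statement is
reduced to a local one. The local statement is proved in sections \ref{solve}
and \ref{return}. The last section says what is left open.


\section{Free maps and their extensions.}\label{free}

Let $P$ be the equation of $Y$ and let $\widehat{Y}\subset\C^{n+1}$ be the cone
$P=0$ without its vertex. Identify $\CPN{m}\backslash H$ with $\C^m$ and set
$R=\C[z_1,\ldots,z_m]$. The polynomials of degree less than $a$ form the
subspace $R_{<a}$. The length of a module or of a sheaf with finite support is
written $|\cdot|$.

Let $M$ be the variety of $(n+1)$-tuples of forms of degree $e$ on $H$ which
define free maps to $Y$. For $f\in M$ denote by
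\begin{itemize}
\item[] $A$ the affine space $f+R_{<e}^{n+1}$;
\item[] $Z$ the set of $F\in A$ with $P(F)=0$;
\item[] $N$ the number $(n+1)\dim R_{<e}-\dim R_{<de}$.
\end{itemize}
Since $P(F)\in R_{<de}$ for all $F\in A$, every component of $Z$ has dimension
at least $N$. The action $F(z)\mapsto t^eF(z/t)$ of $\C^*$ contracts $Z$ to the
point $f$. The union of the spaces $Z$ over all $f\in M$ is denoted by $\cZ$.

An element $F\in Z$ has no zeros on $H$, and therefore has finitely many zeros.
The {\em length} of a zero is the colength, in its local ring, of the ideal
$I_F$ generated by the components of $F$. The space $\Rat_f$ is the set of
$F\in Z$ without zeros.

Let $K_F$ be the kernel and $J_F(de)$ the image of the map of sheaves
\[\nabla P(F):\cO(e)^{n+1}\to\cO(de)\]
on $\CPN{m}$. As $Y$ is smooth, the ideal $J_F$ vanishes only at the zeros of
$F$. If there are none, $K_F$ is an extension of $F^*T_Y$ by $\cO$. Hence $F$
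is free if and only if $H^1(K_F(-1))=0$, that is, if and only if $\nabla P(F)$
maps $R_{<e}^{n+1}$ onto $R_{<de}$.

The restriction of $K_F$ to $H$ is the analogous bundle $K_f$. Its defining
sequence gives $H^i(K_f(-i))=0$ for $i>1$, and freeness gives the same for
$i=1$. By Castelnuovo-Mumford regularity, $K_f$ is globally generated, its
sections generate those of $K_f(a)$ for $a\geqslant 0$, and these bundles have
no higher cohomology. In particular, $M$ is smooth with tangent space
$H^0(K_f)$.

The following statement generalises the fact that rational curves through a
very general point are free \cite[II.3.11]{Kollar}.

\begin{prop}\label{unob}
For any smooth $Y$ and general $f\in M$ we have $H^1(K_F(-1))=0$ for every
$F\in Z$.
\end{prop}

\begin{lem}\label{reg}
Let $F\in Z$ and let $\cT\subset K_F$ be a coherent subsheaf such that
$H^0(\cT)\to H^0(K_f)$ is onto. Then $K_F/\cT$ is supported on a finite subset
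of $\C^m$ and $\cT(-1)$ has no higher cohomology.
\end{lem}

\begin{proof}
By Nakayama's lemma $\cT=K_F$ near $H$. For $a\geqslant 0$ the sequence
\[0\to\cT(a-1)\to\cT(a)\to K_f(a)\to 0\]
is exact on global sections and its last term has no higher cohomology. So
$H^i(\cT(a-1))=H^i(\cT(a))$ for $i>0$, and these groups vanish for large $a$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{unob}]
Decompose $\cZ$ into smooth strata. By generic smoothness, the strata meeting
$Z$ map submersively to $M$ along $Z$. Their tangent vectors at $F$ are
sections of $K_F$, so Lemma~\ref{reg} applies to $\cT=K_F$.
\end{proof}

Thus all maps in $\Rat_f$ are free, and $\Rat_f$ is smooth of dimension $N$ if
it is not empty. When $n+1<d^m$ we have $N<0$ for large $e$. This proves
Theorem~\ref{sharp}(b).


\section{Dimension estimates.}\label{dim}

From now on $n\geqslant d^m+m+2$ and $Y$ is very general. Put
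\[c(\ell)=\max\left\{\,n+1-d^m,\ \lceil\ell^{1/m}\rceil-1\,\right\}.\]
Note that $c(\ell)-m\geqslant 3$ and that $c(\ell)$ tends to infinity.

\begin{prop}\label{codim}
For general $f$ the set of $F\in Z$ having exactly $k\geqslant 0$ zeros, of
lengths $\ell_1,\ldots,\ell_k$, has dimension at most
$N-\sum_i(c(\ell_i)-m)$.
\end{prop}

We deduce this from an estimate for jets. Jet schemes in several variables are
discussed in \cite[\S 5]{Mustata}, where the bound $d^m$ appears and the case
$m=2$ is studied. Let $\fm=(z_1,\ldots,z_m)$.

\begin{lem}\label{jets}
Let $r\geqslant\ell\geqslant 1$. The set of $G\in(R/\fm^r)^{n+1}$ such that
$P(G)=0$ and $I_G$ has colength at least $\ell$ has dimension at most
$n|R/\fm^r|-c(\ell)$.
\end{lem}

\begin{proof}[Proof of Proposition~\ref{codim}]
Let $X$ be a component of the closure of the corresponding subset of $\cZ$
which dominates $M$, and let $F$ be a general point of $X$. Let
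$\cT\subset K_F$ be generated by the tangent space $T_FX$. By Lemma~\ref{reg}
the general fibre of $X\to M$ has dimension at most
\[h^0(\cT(-1))=\chi(\cT(-1))=N+|\cO/J_F|-|K_F/\cT|.\]
So it suffices to prove that, in the local ring $\cO$ of a zero of length
$\ell$,
\begin{equation}\label{local}
|K_F/\cT|\geqslant|\cO/J_F|+c(\ell)-m.
\end{equation}

Place this zero at the origin, choose $s>\ell$ with $\fm^s\subset J_F$ and put
$r=2s$. Every member of $X$ near $F$ has a single zero near the origin. As $F$
is general, the colengths of $I$ and of $\fm^sJ$ at this zero are constant. The
variety $X$ is invariant under affine transformations of $\C^m$. Hence its
members near $F$ that vanish at the origin form a submanifold of codimension
$m$; let $F_\sigma$ be a local parametrisation of it. Its tangent vectors at
$F$ generate a module $\cT_0$ which contains all $z_i\,\partial F/\partial z_l$,
so that $|\cT/\cT_0|\leqslant m$.

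Now let the parameter depend on $z$. For a small tuple $a$ of polynomials of
degree less than $r$, set
\[G_a(z)=F_{a(z)}(z).\]
Then $P(G_a)=0$, and the two colengths are the same for $G_a$ as for $F$.
Indeed, $I_{F_\sigma}$ and $\fm^sJ_{F_\sigma}$ define flat, hence
Cohen-Macaulay, families over the space of parameters. They are supported on
$z=0$, and the length of their intersection with the graph $\sigma=a(z)$ does
not depend on $a$.

Consider the $r$-jets $G_a+\xi$ with $\xi\in\fm^s\cO^{n+1}$. Among them there
is a submanifold through $F$ of dimension $|(\cT_0+\fm^s\cO^{n+1})/\fm^r\cO^{n+1}|$.
On it, $P(G_a+\xi)\equiv\nabla P(G_a)\xi$ lies in the vector bundle with fibres
$\fm^sJ_{G_a}/\fm^r$. Also, the ideal of $G_a+\xi$ has colength $\ell$.
Therefore the set in Lemma~\ref{jets} has dimension at least
\[n|R/\fm^r|-|\cO^{n+1}/(\cT_0+\fm^s\cO^{n+1})|+|\cO/\fm^sJ_F|.\]
Applying $\nabla P(F)$ we see that the middle length is at most
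$|K_F/\cT_0|+|J_F/\fm^sJ_F|$. Hence
$|K_F/\cT_0|\geqslant|\cO/J_F|+c(\ell)$, which gives (\ref{local}).
\end{proof}

\begin{proof}[Proof of Lemma~\ref{jets}]
The sets in question are closed cones. By semicontinuity it is enough to treat
one form, which need not be smooth. We take
\[P_0=\sum_{v}\ y_{v,1}y_{v,2}\cdots y_{v,d},\qquad
v\in\{0,\ldots,d-1\}^{m-1}.\]
It involves only $d^m$ of the $n+1$ variables.

Write $z'=(z_1,\ldots,z_{m-1})$ and $y_{v,i}=\sum_a y_{v,i,a}(z_m)z'^a$. Let
$\epsilon(v,i)$ be the vector whose $l$th entry is $1$ if $i\leqslant v_l$ and
$0$ otherwise, so that $\sum_i\epsilon(v,i)=v$. Give all coefficients of the
series $y_{v,i,a}$ the weight $\|a-\epsilon(v,i)+v/d\|^2$. By convexity, a term
$\prod_iy_{v,i,a_i}$ in the coefficient of $z'^b$ has weight at least
$\|b\|^2/d$, with equality only if
\[a_i=(b-v)/d+\epsilon(v,i)\quad\text{for all } i.\]
For each $b$ there is exactly one such term, and the terms for different $b$
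involve different series. The condition that a product of $d$ series be
divisible by $z_m^t$ has codimension $t$. So the parts of lowest weight of the
equations $P_0(G)=0$ define a set of codimension $|R/\fm^r|$. The same then
holds for the equations themselves.

It remains to see that the other $n+1-d^m$ components of $G$ generate an ideal
of colength at least $\ell$ only in codimension $c(\ell)$. This condition
defines a closed cone on which all these components vanish at the origin, which
gives the first bound. For the second, let $s^m<\ell$. Intersect the cone with
the linear subspace where the $l$th component is a combination of
$z_l,\ldots,z_l^s$ for $l\leqslant m$, and the rest are zero. There the
colength is at most $s^m$ unless one of the first $m$ components is zero. So the
intersection has codimension at least $s$ in the subspace, and the cone has
codimension at least $s$.
\end{proof}

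Proposition~\ref{codim} has three consequences for general $f$.
\begin{itemize}
\item[(i)] $Z$ is a complete intersection of dimension $N$.
\item[(ii)] The elements with at least $k$ zeros have codimension at least $3k$.
\item[(iii)] The elements whose zeros have total length greater than $\kappa$
form a closed set. Its codimension tends to infinity with $\kappa$, uniformly
in $e$.
\end{itemize}
Removing a closed subvariety of codimension at least three from a local
complete intersection changes neither $\pi_0$ nor $\pi_1$ \cite{HL}. Since $Z$
is contractible, $\Rat_f$ is non-empty, connected and simply-connected.

Theorem~\ref{sharp}(a) now follows by induction on $m$, starting from
$\widehat{Y}$. The restriction of a free map $F$ to $H$ is free, because
$H^2(K_F(-2))=0$. Restriction is a submersion, because $H^1(K_F(-1))=0$. Its
general fibre $\Rat_f$ is non-empty and connected.


\section{Reduction to finitely many points.}\label{res}

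Homology is taken with coefficients in an arbitrary field $\Lambda$. None of
the choices below depends on it. We use three standard facts about algebraically
constructible complexes \cite{BBD,KS}. Say that $\cP$ has {\em depth} at least
$a$ if $\cP[a]\in{}^pD^{\geqslant 0}$ for the middle perversity.
\begin{itemize}
\item[(D1)] The constant sheaf on a smooth variety has depth at least the
dimension. Direct image $Rj_*$ under an open embedding does not lower the
depth. Restriction to the zeros of $c$ functions lowers it by at most $c$.
\item[(D2)] If $\cP$ has depth at least $a$ and $\cE$ is a constructible sheaf
whose support has dimension at most $b$, then
$\operatorname{Ext}^i(\cE,\cP)=0$ for $i<a-b$.
\item[(D3)] If $\C^*$ contracts an affine variety to a point, the cohomology of
an equivariant complex is its stalk at that point.
\end{itemize}

First we replace $\Omega^{2m}Y$ by the complement of a discriminant. The
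function $-\log(|P(y)|^2/\|y\|^{2d})$ is a strictly plurisubharmonic exhaustion
of $\CPN{n}\backslash Y$, with compact critical set. Perturb it to a Morse
function. Its descending manifolds have dimension at most $n$, and their union
is a compact set whose complement deformation retracts onto $Y$. Let
$B\subset\C^{n+1}$ be the closed cone over this set. It is a finite union of
smooth images of manifolds of real codimension at least $n$. It meets $P=0$
only at the origin, and $\widehat{Y}\to\C^{n+1}\backslash B$ is a homotopy
equivalence.

The continuous sections of $\cO(e)^{n+1}$ which equal $f$ on $H$ and avoid $B$
form a space homotopy equivalent to $\Omega^{2m}Y$. This space is
simply-connected, since $\widehat{Y}$ is $(n-2)$-connected and
$n\geqslant 2m+3$. Following \cite{M1}, let $\cA=\cA_q$ be the affine space of
sections equal to $f$ on $H$ that are given by polynomials of bidegree
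$(e+q,q)$ in the homogeneous coordinates and their conjugates, divided by the
$2q$th power of the norm. These spaces increase with $q$ and contain $A$. By
the Stone-Weierstrass theorem their union is dense among the continuous
sections equal to $f$ on $H$. The values of an element of $\cA$ at $q$ distinct
points of $\C^m$ can be prescribed arbitrarily.

Let $\Sigma\subset\cA$ be the set of sections that meet $B$. Then
$Z\backslash\Sigma=\Rat_f$, and the homology of $\Omega^{2m}Y$ is the direct
limit over $q$ of that of $\cA\backslash\Sigma$. For $X=Z$ or $X=\cA$ put
\[U_j(X)=\{(F,x)\in X\times(\C^m)^j\ |\ F(x_i)\notin B\text{ for all }i\}.\]

\begin{prop}\label{values}
Given $j$ and $k$, for all large $e$, general $f$ and all $q\geqslant j$ the
inclusion $U_j(Z)\to U_j(\cA)$ is an isomorphism on homology in dimensions
smaller than $k$.
\end{prop}

\begin{proof}[Proof of Theorem~\ref{main}]
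Write $D$ for dualizing complexes and let $\cK$ be the cone of the natural map
$D_Z\to D_\cA$ on $\cA$. For a locally compact space $E$ over $\cA$ set
$h_i(E)=H_c^{-i}(E,\cK)$. If $E$ is closed in $\cA$, this is the relative
homology of the map of pairs $(Z,Z\backslash E)\to(\cA,\cA\backslash E)$. The
spaces $Z$ and $\cA$ are contractible, while $\Rat_f$ and $\Omega^{2m}Y$ are
simply-connected. So it is enough to prove, for any given $k$, that
$h_i(\Sigma)=0$ for $i\leqslant k$ when $e$ is large and $q$ is large in terms
of $k$.

Call $E$ {\em negligible} if $h_i(E)$ vanishes for $i$ below any prescribed
bound once $e$ is large. Let $\Sigma_j\subset\cA\times(\C^m)^j$ be the set
where $F(x_i)\in B$ for all $i$. Its complement is a union of $j$ open sets,
whose intersections are products of spaces $U_{j'}(\cA)$ with affine spaces,
and likewise for $Z$. By Proposition~\ref{values} and the Mayer-Vietoris
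sequence, $\Sigma_j$ is negligible. By induction on $j$, so is its open subset
$\Sigma_j^\circ$ where the $x_i$ are distinct.

We now use the truncated resolution of \cite{M2}. Let $\Sigma^\Delta$ be the
space of pairs $(F,\mu)$, where $\mu$ is a probability measure carried by at
most $k$ points at which $F$ takes values in $B$. It is filtered by the number
$j$ of these points. The $j$th layer is the quotient of the product of
$\Sigma_j^\circ$ with an open simplex by a free action of the symmetric group.
Hence $\Sigma^\Delta$ is negligible.

The projection $\pi:\Sigma^\Delta\to\Sigma$ is proper. Let $\cE$ be the cone of
$\Lambda_\Sigma\to R\pi_*\Lambda$. It remains to show that
\[H_c^{-i}(\cA,\cE\otimes D_\cA)=H_c^{-i}(Z,\cE\otimes D_Z)=0
\quad\text{for } i\leqslant k+1.\]
The stalk of $\cE$ at $F$ is zero if $F^{-1}(B)$ has at most $k$ points. If
this set is finite and larger, the fibre of $\pi$ is the $(k-1)$-skeleton of a
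simplex, and the stalk lies in degree $k-1$. In any case it lies in degrees at
most $(2m+1)k$.

On $Z$ the sets $F^{-1}(B)$ are finite. So $\cE$ is a constructible sheaf
placed in degree $k-1$, with support of codimension at least $3(k+1)$ by (ii).
The group $H_c^{-i}(Z,\cE\otimes D_Z)$ is dual to
$\operatorname{Ext}^i(\cE,\Lambda_Z)$, which vanishes for $i<2k+4$ by (D1) and
(D2).

In $\cA$, the sections with at least $t\leqslant q$ points in $F^{-1}(B)$ have
Hausdorff codimension at least $t(n-2m)\geqslant 3t$. A sheaf whose stalks
vanish outside some set has no compactly supported cohomology above the
Hausdorff dimension of that set, being a direct limit of extensions of constant
sheaves on its locally closed subsets. Apply this with $t=k+1$ to the
cohomology sheaf of $\cE$ in degree $k-1$, and with $t=q$ to the others. The
required vanishing follows for large $q$.
\end{proof}


\section{Relaxing the equation.}\label{relax}

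Fix $j$ and write $T=(\C^m)^j$. Choose a set $S$ of $(m-1)j+1$ linear forms on
$\C^m$ which contains the coordinates and in which any $m$ forms are
independent. For $x\in T$ and $u\in S$ put
\[p_u(z)=\prod_{i}u(z-x_i).\]
The common zeros of the $p_u$ are exactly the points $x_i$.

Let $e>(m+1)j\rho$. Define $Z^\rho$ as the variety of triples $(F,x,h)$, with
$F\in A$, $x\in T$ and $h_u\in R_{<de-j\rho}$ for $u\in S$, such that
\begin{equation}\label{order}
P(F)=\sum_u h_up_u^\rho.
\end{equation}
Let $U^\rho\subset Z^\rho$ be the open set where all $F(x_i)$ are non-zero.
Setting $h=0$ we obtain $Z\times T\subset Z^\rho$ and
$U^\infty=U_j(Z)\subset U^\rho$. For $\rho'\geqslant\rho$ there is a map
$Z^{\rho'}\to Z^\rho$ which multiplies $h_u$ by $p_u^{\rho'-\rho}$.

Let $\fa$ be the ideal generated by all the $p_u^\rho$, and $\fg\subset\fa$ the
ideal generated by those for which $u$ is a coordinate. The generators of $\fg$
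are monic polynomials in separate variables. One can divide by them without
raising degrees, and the remainder $\rmd$ has degree less than $mj\rho$. It
follows that $R_{<e}$ maps onto $R/\fa$. It also follows, on replacing the
$h_u$ by their remainders and dividing what is left, that the right-hand sides
of (\ref{order}) are exactly the elements of $\fa\cap R_{<de}$.

\begin{lem}\label{exact}
$U^\rho$ is smooth of dimension $N+\dim T+\dim R_{<de-j\rho}^S$, and the map
$U^\rho\to U_j(\cA)$ is an isomorphism on homology.
\end{lem}

\begin{proof}
On $U^\rho$ the components of $\nabla P(F)$ generate $R/\fa$. So (\ref{order})
is a submersive equation in $(F,h)$, and $U^\rho\to T$ is a submersion. Let
$x$ consist of $a$ distinct points. The fibre over $x$ is an affine bundle over
the space of maps $\operatorname{Spec}R/\fa\to\widehat{Y}$, which is an
iterated affine bundle over $\widehat{Y}^a$. The fibre of $U_j(\cA)$ is an
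affine bundle over $(\C^{n+1}\backslash B)^a$. Thus our map is an equivalence
on each fibre. For a submersion $\pi$, the complex $R\pi_!D$ computes the
homology of the total space, and its stalks are the shifted homology of the
fibres. The lemma follows.
\end{proof}

The next lemma is the local comparison. The essential point is that $\rho'$
does not depend on $e$.

\begin{lem}\label{compress}
Given $j$, $\kappa$ and $\rho$, there is $\rho'\geqslant\rho$ such that the
following holds for $e>(m+1)j\rho'$ and general $f$. Let
$(F_0,x^0)\in Z\times T$, where the zeros of $F_0$ have total length at most
$\kappa$. For every neighbourhood $W$ of this point in $Z^\rho$ there is a
neighbourhood $W'$ in $Z^{\rho'}$ such that any map of a finite polyhedral pair
\[(K,K_0)\to(U^{\rho'}\cap W',\,U^\infty\cap W')\]
is homotopic in $U^\rho\cap W$, relative to $K_0$, to a map into $U^\infty$.
\end{lem}

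\begin{proof}[Proof of Proposition~\ref{values}]
Write $X=Z\times T$. Let $\cP$ be the derived direct image of the constant
sheaf under $U^\infty\to X$. Let $\cP^\rho$ be the restriction to $X$ of its
derived direct image under $U^\rho\to Z^\rho$. By (D1) and Lemma~\ref{exact}
both have depth at least $\dim X$. Denote by $\cF^\rho$ the fibre of the
natural map $\cP^\rho\to\cP$.

The action
\[(F,x,h)\mapsto\left(t^eF(z/t),\ tx,\ t^{de-j\rho}h(z/t)\right)\]
contracts $Z^\rho$ and $X$ to the same point. Applying (D3) to both we get
$H^*(X,\cP^\rho)=H^*(U^\rho)$, and hence
\[H^*(X,\cF^\rho)=H^*(U^\rho,U^\infty).\]
By Lemma~\ref{exact} we have to show that these groups vanish in degrees
$i\leqslant k$. The same lemma shows that the transition maps
$\cF^\rho\to\cF^{\rho'}$ induce isomorphisms between them.

By (iii) we can choose $\kappa$, independently of $e$, so that the open set
$X^\circ\subset X$ where the total length is at most $\kappa$ has complement of
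codimension greater than $k$. By (D2) the restriction
$H^i(X,\cF^\rho)\to H^i(X^\circ,\cF^\rho)$ is injective for $i\leqslant k$.

Lemma~\ref{compress} says that $\cF^\rho\to\cF^{\rho'}$ is zero on cohomology
sheaves over $X^\circ$. These sheaves lie in non-negative degrees. By the
hypercohomology spectral sequence, a composition of $k+1$ such maps is zero on
$H^i(X^\circ,-)$ for $i\leqslant k$. Start with $\rho=1$ and take $e$ large
enough for all $k+1$ steps. The composition is then both bijective and zero on
$H^i(X,-)$, so $H^i(X,\cF^1)=0$.
\end{proof}


\section{Solving the equation locally.}\label{solve}

Lemma~\ref{compress} is proved in two steps. In this section an approximate
solution is deformed into an exact holomorphic solution near the relevant
points. In the next section the latter is deformed into a polynomial one.
Constants $C$ and $O(\cdot)$ may depend on $(F_0,x^0)$, on $e$ and on the
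orders $\rho$; exponents are tracked explicitly.

Let $\Gamma\subset\C^m$ be a finite set containing the zeros of $F_0$ and the
zeros of $\fg$ for $x=x^0$. Let $\Delta$ be a disjoint union of closed
polydiscs of a sufficiently small radius $r$ centred at the points $y\in\Gamma$.
Let $\cH$ be the product, over $y$, of the algebras of series
$\sum c_a(z-y)^a$ with $\sum|c_a|^2r^{2|a|}(1+|a|)^{2m}<\infty$. It is both a
Hilbert space and a Banach algebra.

We shall need division with parameters. Suppose that $g_1,\ldots,g_m\in\cH$ are
close to polynomials whose common zeros in $\Delta$ lie in $\Gamma$, and let
$V$ be a finite-dimensional complement to the ideal of these polynomials. Then
$\cH=V\oplus(g_1,\ldots,g_m)$. Indeed, surjectivity is an open condition, and
the length of a complete intersection is conserved. The remainder and the
coefficients can be chosen linear in the dividend and holomorphic in $g$.

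A {\em triple of order} $\rho$ is a point
$(G,x,h)\in\cH^{n+1}\times T\times\cH^S$ with $P(G)=\sum h_up_u^\rho$.

\begin{lem}\label{newton}
Given $j$, $\kappa$ and $\rho$, there is $\rho'$ with the following property.
The triples of order $\rho'$ near $(F_0,x^0,0)$ can be continuously deformed,
through triples of order $\rho$, to triples with $h=0$. The deformation fixes
$x$, preserves the conditions $G(x_i)\neq 0$ and is stationary on the triples
with $h=0$.
\end{lem}

\begin{proof}
Let $\mathfrak{n}$ be the ideal of the origin in $\C^{n+1}$. Since $Y$ is
smooth, $\mathfrak{n}^\omega\subset\mathfrak{n}\,(\nabla P)^2$ for some
$\omega\geqslant 2$. Take general linear forms $L_1,\ldots,L_m$ on $\C^{n+1}$
and put
\[\fd_G=\left(L_1(G)^\omega,\ldots,L_m(G)^\omega\right),\qquad Q_G=\cH/\fd_G.\]
For $G$ near $F_0$ the algebra $Q_G$ has constant dimension
$\nu\leqslant(\omega\kappa)^m$. Let $\Ob(G)\in V$ be the remainder of $P(G)$
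modulo $\fd_G$. Call $G$ {\em exact} at a point $y$ of the spectrum of $Q_G$ if
$P(G)\in\fd_G$ at $y$. Observe that if $G_1\equiv G$ modulo $\fd_G$ at $y$,
then $\fd_{G_1}=\fd_G$ at $y$, by Nakayama's lemma. So $G_1$ is exact at $y$
whenever $G$ is.

\smallskip\noindent{\em Step 1. There is a continuous map $G\mapsto G^\circ$ near
$F_0$ such that}
\begin{equation}\label{holder}
\Ob(G^\circ)=0,\qquad |G^\circ-G|\leqslant C|\Ob(G)|^{1/\theta},
\end{equation}
{\em where $\theta$ is bounded in terms of $\kappa$.}

The reduction to finite dimensions used here is in the spirit of
\cite{Drinfeld}. Work on one polydisc, centred at a zero of $F_0$, and let
$F_1$ be the Taylor polynomial of $F_0$ of degree $3\nu$. Then
$F_0=F_1+\sum g_l^0L_l(F_1)^\omega$ with all components of $g^0_l$ in
$\fd_{F_1}$. The map
\[(G_1,g)\mapsto G=G_1+\sum_l g_lL_l(G_1)^\omega,\]
where $G_1$ is a polynomial of degree at most $3\nu$, is therefore a submersion
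at $(F_1,g^0)$. Choose a local section of it. As the polydisc is small, the
generators of $\fd_G$ and $\fd_{G_1}$ differ by an invertible matrix. Hence
$\Ob(G)=\Ob(G_1)$.

Now $|\Ob(G_1)|^2$ is a Nash function whose degree and number of variables are
bounded in terms of $\kappa$. Indeed, its graph is defined by ideal membership
conditions on jets of bounded order. The exponent in the {\L}ojasiewicz
gradient inequality for a Nash function is bounded in terms of these two
numbers \cite{OSS}. So the gradient flow gives a continuous map
$G_1\mapsto G_1^\circ$ satisfying (\ref{holder}). Put
$G^\circ=G_1^\circ+\sum g_lL_l(G_1^\circ)^\omega$.

\smallskip\noindent{\em Step 2. Removing the outermost obstruction.}

The map $G\mapsto G^\circ$ ignores the points $x_i$, so we apply it only far
from them. Put $\delta(y)=\max_u|p_u(y)|$. If $\Ob(G)\neq 0$, let $\delta_G$ be
the largest value of $\delta$ at a point where $G$ is not exact, and let
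$\nu(G)$ be the length of the part of $Q_G$ where $\delta\leqslant\delta_G$. If
$\Ob(G)=0$, put $\nu(G)=0$.

Given $s$, choose $s'\geqslant s$ so that
\[s'>4\nu|S|,\qquad s'/(2\theta)\geqslant s\nu|S|+2\nu.\]
We shall deform the triples of order $s'$, through triples of order $s$, so
that $\nu(G)$ drops whenever it is positive.

For any $t>0$ there is $t'\in[2t,Ct]$ such that no eigenvalue of any $p_u$ on
$Q_G$ has modulus between $t'/2$ and $2t'$. Call such a $t'$ a {\em gap} for
$t$. On the circle of radius $t'$ the resolvents of the $p_u$ are
$O(t^{-\nu})$. Let $\Pi$ be the product of the corresponding spectral
projections. It projects onto the part of $Q_G$ where $\delta<t'$, and the
contour integrals give $|p_u^{s'}\Pi|\leqslant Ct^{s'-\nu|S|}$. If
$t\geqslant\delta_G$, then $\Ob(G)=\Pi\sum h_up_u^{s'}$. Therefore
\begin{equation}\label{ob}
|\Ob(G)|\leqslant C\,\delta_G^{\,3s'/4}.
\end{equation}

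Now set $t=|\Ob(G)|^{2/s'}$. If $t=0$, leave the triple unchanged. Otherwise
(\ref{ob}) gives $\delta_G\geqslant t^{2/3}/C$. Fix a continuous function
$\phi$ which is $0$ on $[0,1/2]$ and $1$ on $[1,\infty)$, and define
\[\chi=\prod_{u\in S}\ \prod_\lambda
\left(1-\phi(|\lambda|/t)\,(p_u/\lambda)^s\right),\qquad
G^+=G^\circ+\chi\cdot(G-G^\circ).\]
Here $\lambda$ runs over the non-zero eigenvalues of $p_u$ on $Q_{G^\circ}$,
with multiplicities. Expanding $1-\chi$ and using (\ref{holder}) we find
\[G^+-G=\sum_up_u^s\,\xi_u,\qquad
|\xi_u|\leqslant Ct^{s'/(2\theta)-s\nu|S|}\leqslant Ct^{2\nu}.\]
The $\xi_u$ depend continuously on the triple, also at $t=0$. By Taylor's
formula the segment from $G$ to $G^+$ is a path of triples of order $s$, with
$h$ varying continuously. The values $G(x_i)$ are constant along it.

Let $t'$ be a gap for this $t$. Near the base point $t$ is small, so
$t'<\delta_G$. Both $G^\circ$ and $G^+$ are within $O(t^{2\nu})$ of $G$, so no
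eigenvalue crosses the circle of radius $t'$ on the segments leading to them.
Hence the parts of $Q_G$, $Q_{G^\circ}$ and $Q_{G^+}$ where $\delta>t'$ have
the same length. At each point of this part of $Q_{G^\circ}$ we have
$\chi\in\fd_{G^\circ}$, by the Cayley-Hamilton theorem. By the observation
above, $G^+$ is exact there and $\fd_{G^+}=\fd_{G^\circ}$. These points
therefore account for the whole part of $Q_{G^+}$ where $\delta>t'$. Thus
\[\nu(G^+)\leqslant\operatorname{rank}\Pi<\nu(G).\]

Obtain $\rho'$ from $\rho$ by iterating the rule $s\mapsto s'$ exactly
$(\omega\kappa)^m$ times, using this number in place of $\nu$. Applying the
deformations in turn, we arrive at triples of order $\rho$ with $\Ob(G)=0$.

\smallskip\noindent{\em Step 3. The remaining error.}

By division, $P(G)=\sum g_lL_l(G)^\omega$ with $g$ depending continuously on
$G$ and vanishing when $P(G)=0$. There is a holomorphic map $\psi(g,y)$,
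defined for small $g\in\C^m$ and for $y$ in any given ball, such that
\[P(\psi(g,y))=P(y)-\sum_l g_lL_l(y)^\omega,\qquad
|\psi(g,y)-y|\leqslant C|g||y|.\]
This is Tougeron's implicit function theorem \cite{Tougeron}: one substitutes
$\psi=y+\sum_b\partial_bP(y)\,w_b$ and solves for the vectors $w_b$, using
$L_l^\omega\in\mathfrak{n}\,(\nabla P)^2$. The triples
$(\psi(\tau g,G),\,x,\,(1-\tau)h)$ with $\tau\in[0,1]$ have order $\rho$ and
complete the deformation.
\end{proof}


\section{Returning to polynomials.}\label{return}

We keep the notation of the previous section and now use the genericity of $f$.

\begin{lem}\label{flow}
There are a neighbourhood of $(F_0,x^0)$ in the set of pairs
$(G,x)\in\cH^{n+1}\times T$ with $P(G)=0$, and a constant $C$, such that for
every $\epsilon>0$ there is a deformation $(G_\tau,x_\tau)$, $\tau\in[0,1]$, of
this neighbourhood in $\cH^{n+1}\times T$ with the following properties. It is
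stationary on $Z\times T$ and moves $(G,x)$ by at most $C|G-F_0|$. Moreover,
\[|P(G_\tau)|\leqslant C\epsilon,\qquad
|G_\tau(x_{\tau,i})|\geqslant|G(x_i)|/2-C\epsilon,\qquad
\operatorname{dist}(G_1,A)\leqslant C\epsilon.\]
\end{lem}

The deformation is the flow of a controlled vector field, as in \cite{Verdier}.
To construct it we need a refinement of Proposition~\ref{unob}.

Put $\nu_0=(\omega\kappa)^m+j$ and let $\mathcal{R}$ be the space of
$(n+1)$-tuples of polynomials of degree at most $\max(e,2m\nu_0)$. Consider the
following data: an element $G\in\mathcal{R}$; at most $j$ points $x_i$, with
linear forms $\beta_i$ on $\C^{n+1}$; monic polynomials
$q_1(z_1),\ldots,q_m(z_m)$ of the same degree, at most $\nu_0$; and a linear
form $\alpha$ on $R/(q_1,\ldots,q_m)$. Let $\varphi$ be the remainder of $P(G)$
modulo $(q_1^2,\ldots,q_m^2)$. Call a linear form on $\mathcal{R}$ {\em
critical} at $F$ if it is a limit of forms
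\[\lambda=\alpha\circ\nabla P(G)+\sum_i\beta_i\circ\ev_{x_i}\]
along a sequence of data in which $G$ tends to $F$, the $x_i$ and $q_l$
converge, and
\[\alpha\otimes\varphi,\qquad\beta_i\otimes G(x_i),\qquad
\beta_i\circ\partial G(x_i)\]
all tend to zero. Here $\partial G$ is the derivative with respect to $z$.

\begin{lem}\label{critical}
For general $f$ and every $F\in Z$, the sections of $K_F$ annihilated by all
the forms critical at $F$ map onto $H^0(K_f)$.
\end{lem}

\begin{proof}
Fix the number of points and the degree of the $q_l$; there are finitely many
choices. Send the data to $(G,x,q,\lambda)$ together with the three displayed
quantities. This is a polynomial map. Let $E$ be the part of the closure of its
image where the three quantities vanish. The critical forms are given by the
points of $E$.

We claim that the 1-form $\lambda(dG)$ vanishes on every irreducible subvariety
$E'\subset E$. On the space of data we have
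\[\lambda(dG)+\sum_i\beta_i\bigl(\partial G(x_i)\,dx_i\bigr)
=\alpha(d\varphi)+\sum_i\beta_i\bigl(d(G(x_i))\bigr),\]
because the variation of $P(G)-\varphi$ lies in $(q_1,\ldots,q_m)$. Choose a
smooth birational model of the space of data which maps to the closure of the
image and contains a prime divisor dominating $E'$. Let $t$ be a local equation
of this divisor at a general point. There $\alpha=t^a\alpha_0$ and
$\varphi=t^b\varphi_0$, with $\alpha_0$ and $\varphi_0$ regular and
$a+b\geqslant 1$. Hence $\alpha(d\varphi)$ is regular and restricts to zero on
the divisor. The same argument applies to the other terms on the right, and the
claim follows.

Let $X\subset\cZ$ be irreducible. Decompose the part of $E$ over $X$ into
smooth pieces. By generic smoothness, they are all submersive over a dense open
subset of $X$. On this subset the critical forms annihilate the tangent spaces
of $X$. By Noetherian induction, $\cZ$ has a stratification whose tangent
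spaces are annihilated by all critical forms. For general $f$ its strata map
submersively to $M$ along $Z$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{flow}]
Let $\cH_0\subset\cH^{n+1}$ be the kernel of $\nabla P(F_0)$, and write
\[\cH^{n+1}=R_{<e}^{n+1}\oplus E\oplus E',\]
where $E\subset\cH_0$ and $E'$ are closed subspaces and
$R_{<e}^{n+1}\oplus E=R_{<e}^{n+1}+\cH_0$. Let $\sigma$ be the projection onto
$E$.

Suppose that $\nabla P(F_0)\xi\in R_{<de}$ for some $\xi\in\cH^{n+1}$. This
polynomial is a section of $J_{F_0}(de-1)$, so by Proposition~\ref{unob} it
lies in the image of $R_{<e}^{n+1}$. Thus $\nabla P(F_0)$ is injective as a map
$E'\to\cH/R_{<de}$. Its image has finite codimension and is therefore closed.
As $P(A)\subset R_{<de}$, it follows that near $F_0$
\begin{equation}\label{slice}
\sigma(G-F_0)=0\quad\text{implies}\quad
\operatorname{dist}(G,A)\leqslant C|P(G)|.
\end{equation}

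We claim that for all $(G,x)$ near $(F_0,x^0)$, and all continuous linear forms
$\mu$ on $E$, $\alpha$ on $\cH$ and $\beta_i$ on $\C^{n+1}$,
\begin{multline}\label{dual}
|\mu|/C\leqslant
\Bigl|\mu\circ\sigma-\alpha\circ\nabla P(G)-\sum_i\beta_i\circ\ev_{x_i}\Bigr|\\
+|\alpha||P(G)|
+\sum_i\Bigl(|\beta_i||G(x_i)|+|\beta_i\circ\partial G(x_i)|\Bigr).
\end{multline}
If not, there is a sequence with $(G,x)\to(F_0,x^0)$ and $|\mu|=1$ along which
the right-hand side tends to zero.

On each polydisc, let $q_l(z_l)$ be the characteristic polynomial of $z_l$ on
the corresponding part of $Q_G$, multiplied by the $l$th coordinates of
$z-x_i$ for all $x_i$ in that polydisc. The first factor lies in $\fd_G$, with
bounded coefficients. So $q_l=\nabla P(G)\xi_l$, where $\xi_l$ is bounded and
vanishes at the $x_i$. Evaluating the first term on the right of (\ref{dual})
on multiples of $\xi_l$, we see that $\alpha$ is bounded on the ideal $(q)$.
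Hence $\alpha=\alpha'+\alpha''$, where $\alpha'$ is $\alpha$ composed with the
remainder modulo $(q)$, and $\alpha''$ is bounded. The forms
\[\alpha'\circ\nabla P(G)+\sum_i\beta_i\circ\ev_{x_i}\]
are then bounded and vanish on $(q)\cH^{n+1}$. A subsequence converges in norm
to a form $\lambda$ which depends only on finite jets at $\Gamma$. On $\cH_0$
the forms $\alpha''\circ\nabla P(G)$ tend to zero, so there $\mu\circ\sigma$
tends to $\lambda$. Consequently, $\lambda$ is non-zero on $\cH_0$ but vanishes
on $\cH_0\cap R_{<e}^{n+1}=H^0(K_{F_0}(-1))$.

The contribution of each polydisc to $\lambda$ is critical at $F_0$. To see
this, replace $G-F_0$ by its remainder modulo $(q_1^2,\ldots,q_m^2)$ on that
polydisc. This changes none of the relevant quantities, and
$|\alpha'||\varphi|\leqslant C|\alpha||P(G)|$. The product of this contribution
with any polynomial $a$ is also critical, as one sees by using $a\alpha'$ and
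$a(x_i)\beta_i$. Therefore $\lambda$ vanishes on the stalks of the whole
subsheaf $\cT\subset K_{F_0}$ generated by the sections of
Lemma~\ref{critical}. By Lemma~\ref{reg}, $H^0(K_{F_0}(-1))$ maps onto the
finite-dimensional space $H^0(K_{F_0}/\cT)$. So $\lambda$ vanishes on $\cH_0$,
a contradiction. This proves (\ref{dual}).

At each $(G,x)$ give the tangent vectors $(\xi,\zeta)$ of $\cH^{n+1}\times T$
the squared norm
\[|\xi|^2+|\zeta|^2+\frac{|\nabla P(G)\xi|^2}{|P(G)|^2+\epsilon^2}
+\sum_i\frac{|\xi(x_i)+\partial G(x_i)\zeta_i|^2}{|G(x_i)|^2+\epsilon^2}.\]
For $v\in E$ take the shortest vector with $\sigma(\xi)=-v$. It depends
smoothly on $(G,x)$ and linearly on $v$. By (\ref{dual}) and duality, its norm
is at most $C|v|$, with $C$ independent of $\epsilon$. Starting at $(G,x)$,
follow this vector field for unit time with $v=\sigma(G-F_0)$. The required
estimates follow from Gronwall's inequality and (\ref{slice}). On $Z\times T$
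we have $v=0$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{compress}]
Take $\rho'$ from Lemma~\ref{newton}. Restrict the given family of triples to
$\Delta$, and apply Lemma~\ref{newton} and then Lemma~\ref{flow}. We get a
homotopy of triples $(G,x,h)$, stationary on $K_0$, with
$P(G)=\sum h_up_u^\rho+O(\epsilon)$. It stays as close to $(F_0,x^0,0)$ as we
wish if $W'$ is small. By compactness of $K$, the values $|G(x_i)|$ have a
positive lower bound independent of small $\epsilon$. At the end $h=0$ and $G$
is within $O(\epsilon)$ of $A$.

Choose a continuous affine projection $G\mapsto\overline{G}$ onto $A$ and put
\[F=\overline{G}+\rmd(G-\overline{G}),\]
the remainder being taken modulo $\fg$. Then $F\in A$ and $F\equiv G$ modulo
$\fg$, so $F(x_i)=G(x_i)$. Also, $F=G$ if $G\in A$. Taylor's formula gives
$P(F)=\sum h'_up_u^\rho+O(\epsilon)$ on $\Delta$, with $h'=h+O(|F-G|)$. Replace
the $h'_u$ by their remainders and divide the polynomial that is left over by
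the generators of $\fg$. This produces $h''_u\in R_{<de-j\rho}$, depending
continuously on the data, such that
\[P(F)=\sum_uh''_up_u^\rho+O(\epsilon),\qquad
|h''|\leqslant C(|h|+|F-G|+\epsilon).\]
On $K_0$ we have $h''=0$. At the start of the homotopy there is no error, and a
segment joins $h''$ to the image of the original $h$ in $U^\rho$.

All the triples $(F,x,h'')$ lie in a compact set, independent of $\epsilon$, on
which $F(x_i)\neq 0$. So as $\epsilon$ tends to zero the homotopy approaches
$U^\rho\cap W$ uniformly, and its end approaches $U^\infty$. The first space is
a neighbourhood retract in the ambient affine space, and the second is a
neighbourhood deformation retract in the first. For small $\epsilon$ these
retractions give the required homotopy.
\end{proof}

This completes the proof of Theorem~\ref{main}.


\section{Final remarks.}

The generality of $Y$ was used only in Lemma~\ref{jets}. Theorem~\ref{main}
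therefore holds for every smooth hypersurface with $n\geqslant d^m+m+2$ that
satisfies this lemma, which is a condition on the singularity of its cone.

The values $d^m-1\leqslant n\leqslant d^m+m+1$ are not covered by either
theorem. Some additive constant is necessary: for $m=1$ and a cubic threefold,
the multiple covers of the lines through a general point make $\Rat_f$
disconnected; see \cite[Example 1.1.5]{Beraldo}.

Unlike the theorems of Segal and Mostovoy, Theorem~\ref{main} comes with no
linear bound for $e_0$ in terms of $k$. The loss occurs in the repeated use of
the {\L}ojasiewicz exponent in section~\ref{solve}. Finally, the argument says
nothing about special maps $f$, and for this reason it does not extend, as it
stands, to the spaces of maps with no condition on a hyperplane.

\begin{thebibliography}{99}

\bibitem{Aumonier} A.\ Aumonier, The topology of spaces of holomorphic maps to
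projective space, arXiv:2402.05500.

\bibitem{BBD} A.\ Beilinson, J.\ Bernstein and P.\ Deligne, Faisceaux pervers,
Ast\'erisque 100 (1982).

\bibitem{Beraldo} D.\ Beraldo, Stability for holomorphic spheres in rationally
connected varieties, arXiv:2612.51002.

\bibitem{BHM} C.\ P.\ Boyer, J.\ C.\ Hurtubise and R.\ J.\ Milgram, Stability
theorems for spaces of rational curves, International Journal of Mathematics 12
(2001) 223--262.

\bibitem{BS} T.\ Browning and W.\ Sawin, A geometric version of the circle
method, Annals of Mathematics 191 (2020) 893--948.

\bibitem{BY} T.\ Browning and S.\ Yamagishi, Rational surfaces on low degree
hypersurfaces, arXiv:2508.18938.

\bibitem{CJS} R.\ L.\ Cohen, J.\ D.\ S.\ Jones and G.\ B.\ Segal, Stability for
holomorphic spheres and Morse theory, Contemporary Mathematics 258 (2000)
87--106.

\bibitem{dJS} A.\ J.\ de Jong and J.\ Starr, Higher Fano manifolds and rational
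surfaces, Duke Mathematical Journal 139 (2007) 173--183.

\bibitem{Drinfeld} V.\ Drinfeld, On the Grinberg-Kazhdan formal arc theorem,
arXiv:math/0203263.

\bibitem{Guest} M.\ Guest, The topology of the space of rational curves on a
toric variety, Acta Mathematica 174 (1995) 119--145.

\bibitem{HL} H.\ Hamm and L\^e D.\ T., Rectified homotopical depth and
Grothendieck conjectures, The Grothendieck Festschrift II, Birkh\"auser, 1990,
311--351.

\bibitem{KS} M.\ Kashiwara and P.\ Schapira, Sheaves on manifolds,
Springer-Verlag, 1990.

\bibitem{Kirwan} F.\ Kirwan, On spaces of maps from Riemann surfaces to
Grassmannians and applications to the cohomology of moduli of vector bundles,
Arkiv f\"or Matematik 24 (1986) 221--275.

\bibitem{Kollar} J.\ Koll\'ar, Rational curves on algebraic varieties,
Springer-Verlag, 1996.

\bibitem{Mishra} H.\ Mishra, Morphism spaces on low degree hypersurfaces,
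arXiv:2609.20783.

\bibitem{M1} J.\ Mostovoy, Spaces of rational maps and the Stone-Weierstrass
theorem, Topology 45 (2006) 281--293.

\bibitem{M2} J.\ Mostovoy, Truncated simplicial resolutions and spaces of
rational maps, Quarterly Journal of Mathematics 63 (2012) 181--187.

\bibitem{MM} J.\ Mostovoy and E.\ Mungu\'{\i}a-Villanueva, Spaces of morphisms
from a projective space to a toric variety, Revista Colombiana de Matem\'aticas
48 (2014) 41--53.

\bibitem{Mustata} M.\ Musta\c{t}\u{a}, The dimension of jet schemes of singular
varieties, arXiv:1404.7731.

\bibitem{OSS} B.\ Osi\'nska-Ulrych, G.\ Skalski and S.\ Spodzieja, Effective
{\L}ojasiewicz gradient inequality and finite determinacy of non-isolated Nash
function singularities, arXiv:1812.04883.

\bibitem{Segal} G.\ Segal, The topology of spaces of rational functions, Acta
Mathematica 143 (1979) 39--72.

\bibitem{Tougeron} J.-C.\ Tougeron, Id\'eaux de fonctions diff\'erentiables,
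Springer-Verlag, 1972.

\bibitem{V} V.\ A.\ Vassiliev, Complements of discriminants of smooth maps:
topology and applications, revised edition, American Mathematical Society,
1994.

\bibitem{Verdier} J.-L.\ Verdier, Stratifications de Whitney et th\'eor\`eme de
Bertini-Sard, Inventiones Mathematicae 36 (1976) 295--312.

\end{thebibliography}
\end{document}
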